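# Min-max optimization is easy against one variable and needs brute force against two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study approximate stationary points of smooth nonconvex-nonconcave min-max problems on $[0,1]^d\times[0,1]^k$. For $k=1$ we recast the problem as a mountain pass problem and solve it with $O(\varepsilon^{-4})$ gradient queries, using the two-point idea of Lewis and Pang. For $2\le k\le d$, $d\ge5$ and $\varepsilon\le d^{-C}$, we show that the query complexity is $(1/\varepsilon)^{\Theta(d)}$. The problem is also PPAD-hard for $k=2$, both at inverse-polynomial accuracy and, at exponentially small accuracy, in total dimension seven.

## 1. Introduction

Let $f:[0,1]^d\times[0,1]^k\to[-1,1]$, with $f$ and $\nabla f$ both 1-Lipschitz in the Euclidean norm. Following [3], a point $(x,y)$ is **$\varepsilon$-stationary** for $\min_x\max_y f$ if

$$\partial_{x_i}f(x,y)\,(x_i-r)\le\varepsilon,\qquad \partial_{y_j}f(x,y)\,(r-y_j)\le\varepsilon\qquad\text{for all } i,j \text{ and } r\in[0,1].\tag{1}$$

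These are the approximate fixed points of projected gradient descent-ascent. Exact ones exist by Brouwer's theorem. Let $Q(d,k,\varepsilon)$ be the number of queries to $(f,\nabla f)$ that a randomized algorithm needs to find such a point with probability $2/3$. It is symmetric in $d$ and $k$.

### Previous results

Daskalakis, Skoulakis and Zampetakis [8] proved hardness when the constraints couple the two players. The case of product constraints remained open until 2026. To my knowledge, the best results are the following.

* Bernasconi and Castiglioni [2] proved PPAD-hardness. This was extended to quadratic objectives in [1, 4]. In these reductions the dimensions of both players grow.
* Bernasconi, Castiglioni, Celli and Hollender [3] proved $Q(d,d,1/\mathrm{poly}(d))\ge 2^{d^{\Omega(1)}}$. Their parameters give $2^{\Omega(d^{1/36})}$. Exhaustive search takes $(1/\varepsilon)^{O(d)}$ queries.
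* Kalavasis, Patsilinakos, Skoulakis and Zampetakis [11] proved CLS-hardness for $d=k=1$, together with a deterministic query bound $(1/\varepsilon)^{\Omega(1)}$. They note that the PPAD-hardness reductions do not reach constant dimension.
* Polynomial algorithms require further structure, such as concavity or a Polyak–Łojasiewicz condition [13], or a maximization domain that shrinks with $\varepsilon$ ([14], for a related solution concept). The general method of [7] converges, without a polynomial bound.

### New results

**Theorem 1.** For $k=1$ and $0<\varepsilon\le1$, a deterministic algorithm finds an $\varepsilon$-stationary point using $O(\varepsilon^{-4})$ gradient queries and $\mathrm{poly}(d,1/\varepsilon)$ time. The query bound does not depend on $d$.

**Theorem 2.** There is a constant $C$ such that, for all $d\ge5$, $2\le k\le d$ and $0<\varepsilon\le d^{-C}$,
$$Q(d,k,\varepsilon)=(1/\varepsilon)^{\Theta(d)}.$$

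**Theorem 3.** Suppose $f$ and $\nabla f$ are given by a polynomial-time program. For $k=2$, finding an $\varepsilon$-stationary point is PPAD-hard in each of these cases:

1. $\varepsilon=1/\mathrm{poly}(d)$;
2. $d=5$ and $\varepsilon$ is written in binary.

Membership in PPAD is known [8]. Theorem 2 determines the query complexity up to the constant in the exponent. At inverse-polynomial accuracy it raises the bound of [3] to $2^{\Omega(d\log d)}$, while reducing the maximizer's dimension from $d$ to 2. By Theorem 1, this dimension cannot be reduced further.

### Ideas and credit

Lewis and Pang [12] locate a mountain pass without storing a path. They keep two points in different components of a sublevel set and use bisection to bring them together. They point out an obstacle: it is hard to tell whether two points lie in the same component.

We turn a min-max problem with $k=1$ into a landscape with two absorbing sides. Gradient descent tells us the side of a point, and this test replaces the test for components. The resulting alternation of descent and bisection is known in fluid dynamics as edge tracking [15].

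For $k=2$ the two sides become a circle, which two points cannot bracket. Theorems 2 and 3 show that no other method works either. Their main ingredient is a *motor*: a periodic family of min-max problems whose value increases with the parameter at every stationary point, except at points that solve a hard Brouwer instance. We use it to cancel critical points in pairs, in the spirit of discrete Morse theory [9].

Terms of the form $F(x)\cdot(y-x)+M\|y-x\|^2$, and the use of an inner and an outer hard instance, come from [2, 3]. Domino tilings were related to PPAD in [10].

Throughout, $S(r)=3r^2-2r^3$ on $[0,1]$, extended by $0$ on the left and $1$ on the right. Then

$$S(1-r)=1-S(r),\qquad 3\sqrt{S(1-S)}\le S'\le\min\{3/2,\;6\sqrt S\}.\tag{2}$$

## 2. One maximizing variable: proof of Theorem 1

Put $\rho=\varepsilon/40$ and $\gamma(t)=(2+3t-t^3)/4$. The function $\gamma$ maps $[-1,1]$ onto $[0,1]$, and $\gamma'(t)=\frac34(1-t^2)$. On $E=[0,1]^d\times[-1,1]$ define

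$$\Phi(x,t)=f(x,\gamma(t))-16\rho t^2 .$$

The values of $\Phi$ lie in an interval of length 3. Also $\|\nabla\Phi\|\le2$, and $\nabla\Phi$ is Lipschitz with constant $1+\frac32+32\rho\le4$.

We *descend in all variables*, including $t$. Let $Tz=\Pi_E(z-\nabla\Phi(z)/4)$, where $\Pi_E$ is the projection onto $E$. The map $T$ is 2-Lipschitz. With $N_E$ denoting the normal cone, the standard estimates for a projected gradient step are

$$\Phi(Tz)\le\Phi(z)-2\|Tz-z\|^2,\qquad \operatorname{dist}\big(-\nabla\Phi(Tz),N_E(Tz)\big)\le8\|Tz-z\|.\tag{3}$$

Call the sets $\{t=1\}$ and $\{t=-1\}$ the *faces*. Call the step from $z$ *short* if $\|Tz-z\|\le\rho$.

**Lemma 4.**

(a) If $z$ is within $2\rho$ of a face, then $Tz$ lies on that face.

(b) If a short step ends at $(x,t)$ with $|t|<1$, then $(x,\gamma(t))$ is $\varepsilon$-stationary.

*Proof.* We have $\partial_t\Phi=\gamma'(t)\,\partial_yf-32\rho t$.

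(a) If $t\ge1-2\rho$, then $\gamma'(t)\le3\rho$, so $\partial_t\Phi\le-8\rho$. The step therefore reaches $t=1$. The other face is symmetric.

(b) By (3), the conditions on $x$ in (1) hold, and $|\gamma'(t)\partial_yf-32\rho t|\le8\rho$. Suppose $\partial_yf\ge0$, the other case being symmetric. Then $t\ge-1/4$ and $\gamma'(t)\partial_yf\le40\rho=\varepsilon$. For $-1/4\le t<1$,
$$\frac{1-\gamma(t)}{\gamma'(t)}=\frac{(1-t)(2+t)}{3(1+t)}\le1.$$
Hence $\partial_yf\cdot(1-\gamma(t))\le\varepsilon$. ∎

**The side test.** Given $z$, iterate $T$ until the orbit reaches a face or takes a short step. By (3), this takes $O(\rho^{-2})$ steps. If a short step ends off the faces, Lemma 4(b) gives a solution and the whole algorithm stops. Otherwise, call the face reached the *side* of $z$. The faces are invariant under $T$, so $z$ and $Tz$ have the same side.

Given two points with opposite sides, one side test at their midpoint yields such a pair at half the distance. Call this a *bisection*.

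**The algorithm.** Start from $(0,-1)$ and $(0,1)$, and bisect until the pair $a,b$ satisfies $\|a-b\|\le\rho/2$. Then repeat the following round.

1. Compute $Ta$ and $Tb$. If either step is short and ends off the faces, output the solution from Lemma 4(b).
2. Otherwise, bisect the pair $Ta,Tb$ until its distance is at most $\rho/2$. Call the new pair $a,b$.

Consider a round that does not stop. Neither step is short. Indeed, if a short step ended on a face, both $a$ and $b$ would be within $2\rho$ of that face, and Lemma 4(a) would give them the same side. So both steps lower $\Phi$ by at least $2\rho^2$.

Since $\|Ta-Tb\|\le\rho$, one bisection suffices. By smoothness, $\Phi\le\max\{\Phi(Ta),\Phi(Tb)\}+\rho^2/2$ on the segment $[Ta,Tb]$. Thus each round lowers $\max\{\Phi(a),\Phi(b)\}$ by at least $3\rho^2/2$.

There are $O(\rho^{-2})$ rounds, each using $O(\rho^{-2})$ queries. The initial bisections use $O(\rho^{-2}\log(1/\rho))$ queries.

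To bound bit lengths, follow each application of $T$ by rounding to a fixed dyadic grid, with error at most $\rho^2/100$ and with the faces preserved. Define sides using the rounded map, and test shortness before rounding. A step that is not short still lowers $\Phi$ by $1.98\rho^2$. The segment now has length at most $1.1\rho$, so two bisections suffice and each round still gains $\rho^2$. This proves Theorem 1. ∎

## 3. The reduction

An instance of **Brouwer$(m)$** is a colouring $\chi:\mathbb Z^2\to\{0,1,2\}$ that obeys the following rule outside $\{1,\dots,m-1\}^2$:

$$\chi(i,j)=\begin{cases}1& i\le0,\\ 2& i>0,\ j\le0,\\ 0&\text{otherwise.}\end{cases}\tag{4}$$

A solution is a unit square whose corners carry all three colours. Every solution lies in $[0,m]^2$. An instance for $m$ is also an instance for any larger $m$.

**Fact 5.**

(a) Brouwer$(m)$ is PPAD-complete when $\chi$ is given by a circuit and $m$ is written in binary [5].

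(b) Its randomized query complexity is $\Omega(m)$ [6].

Part (b) is stated in [6] in the following form. Let $\phi:\{1,\dots,m-1\}^2\to\{0,\pm e_1,\pm e_2\}$ never point out of the grid, and never take opposite nonzero values at $\ell_\infty$-neighbours. Then finding a zero of $\phi$ takes $\Omega(m)$ expected queries.

To deduce (b), colour a point 1 if $\phi=e_1$, 2 if $\phi=e_2$, and 0 otherwise. In any unit square, the presence of colour 1 excludes the value $-e_1$ and excludes corners with $i=m$. Likewise, colour 2 excludes $-e_2$ and $j=m$. So in a solution, a corner of colour 0 is a zero of $\phi$. Solutions can be checked, so the bound also holds for bounded-error algorithms.

Fix $n\ge1$ and an odd $q\ge3$. Put $N=q^n$ and $m=\lfloor N/3\rfloor$.

**Proposition 6.** There is an absolute constant $C_1$ with the following property. Each instance $\chi$ of Brouwer$(m)$ defines a function $f$ as in Section 1, with $d=4n+1$ and $k=2$, such that:

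* $f$ and $\nabla f$ can be evaluated with $O(1)$ queries to $\chi$;
* any $(nq)^{-C_1}$-stationary point yields a solution of $\chi$ after $O(1)$ further queries.

On rational inputs, both computations take time polynomial in $n$, $\log q$ and the input length.

Sections 4–6 prove this proposition.

**Conventions.** "Poly" denotes a bound $(nq)^{O(1)}$ that does not depend on $\chi$. Named poly bounds are taken to be integer powers of $nq$. A $C^1$ function on a box is *tame* if its values, its gradient, and the Lipschitz constant of its gradient are at most poly.

A point of a box is **$\delta$-KKT** for $G$ if each minimizing coordinate satisfies

* $\partial G\le\delta$, unless the coordinate is at its lower endpoint, and
* $\partial G\ge-\delta$, unless the coordinate is at its upper endpoint,

and each maximizing coordinate satisfies the same conditions for $-G$. The only maximizing variables below are $y_1,y_2$. For $\lambda>0$, a $\delta$-KKT point of $\lambda G$ is a $(\delta/\lambda)$-KKT point of $G$.

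## 4. Folding a long path into a small box

The reflected Gray code lists $\{0,\dots,q-1\}^n$ recursively. For $a=0,\dots,q-1$ in turn, it lists the words with first digit $a$. Their remaining digits run through the shorter code forwards if $a$ is even and backwards if $a$ is odd. Write $\iota(\cdot)\in\{0,\dots,N-1\}$ for the position of a word.

Let $\tau(r)=q-1$ if $\lfloor r\rfloor$ is even, and $\tau(r)=0$ otherwise. Since $q$ is odd, the list runs from $(0,\dots,0)$ to $(q-1,\dots,q-1)$. By induction, the consecutive pairs are exactly the pairs

$$(\pi,a,\tau(a),\dots,\tau(a)),\qquad(\pi,a+1,\tau(a),\dots,\tau(a)),\tag{5}$$

where $\pi$ is any prefix. In particular, consecutive words are lattice neighbours.

We construct a potential on $Z=[0,q-1]^n$ whose approximate KKT points all lie near this path. Call a coordinate *undecided* if its distance from $\mathbb Z$ exceeds $1/3$.

**Lemma 7.** There is an explicit tame function $h:Z\to[0,\infty)$ such that:

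(a) $\partial_1h(z)=0$ whenever $\operatorname{dist}(z_1,\mathbb Z)\le1/6$.

(b) If $h(z)<1/6$, at most one coordinate is undecided. Rounding it up or down, and rounding the others to the nearest integer, gives consecutive words.

(c) For every $\delta>0$, each $\delta$-KKT point of $h$ satisfies $h\le\mathrm{poly}\cdot\sqrt\delta$.

*Proof.* Let $\beta(r)=S(6\operatorname{dist}(r,\mathbb Z)-1)$. For $j<n$ put

$$\beta_j=\beta(z_j),\qquad D_j=\sum_{l>j}|z_l-\tau(z_j)|,\qquad \varphi_j(D)=D+(n-j)\,nq\,S(6D).$$

Define
$$h_n=0,\qquad h_j=(1-\beta_j)h_{j+1}+\beta_j\,\varphi_j(D_j),\qquad h=h_1 .$$
With $W_j=\prod_{i<j}(1-\beta_i)$, we have for every $j$

$$h=\sum_{i<j}W_i\beta_i\,\varphi_i(D_i)+W_jh_j.\tag{6}$$

On $Z$, the function $D_j$ is affine in $z_{j+1},\dots,z_n$. It jumps in $z_j$ only at integers, near which $\beta_j$ vanishes. So (6) with $j=n$ shows that $h$ is tame. The same argument applies to every $h_j$. Part (a) is immediate.

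Next we show that

$$\varphi_j(D_j)-h_{j+1}\ge D_j.\tag{7}$$

If $D_j<1/6$, all later $\beta_l$ vanish, so $h_{j+1}=0$. Otherwise $\varphi_j(D_j)=D_j+(n-j)nq$. In that case, $h_{j+1}$ is a convex combination of $0$ and the numbers $\varphi_i(D_i)$ with $i>j$, each of which is at most $(n-j)nq$. This proves (7).

It follows that $h_j\ge h_{j+1}+\beta_jD_j$, and hence $h\ge\beta_jD_j$. Suppose $h<1/6$ and $z_j$ is undecided, with $j<n$. Then $\beta_j=1$, so $D_j<1/6$. All later coordinates are therefore within $1/6$ of $\tau(z_j)$. Together with (5), this gives (b).

For (c), let $P\ge2$ be a poly bound on all $\varphi_j(D_j)$, $\varphi_j'$ and $|\partial_lh_j|$. We show that $h\le2nP^2\sqrt\delta$. If $\delta>1/(8nP)$, this follows from $h\le P$. So assume $\delta\le1/(8nP)$.

If all $\beta_j\le\delta$, then $h\le nP\delta$. Otherwise let $j$ be the first index with $\beta_j>\delta$. Then $W_j\ge1/2$. The sum in (6) is at most $nP\delta$, and so is the absolute value of its derivative in any $z_l$ with $l\ge j$. There are two cases.

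* *$\beta_j\le1-\delta$.* By (2), $|\beta'(z_j)|\ge12\sqrt\delta$. Also $z_j$ is not an endpoint. By (6) and (7),
$$\delta\ge|\partial_jh|\ge6\sqrt\delta\,D_j-nP\delta.$$
Hence $D_j\le nP\sqrt\delta$.

* *$\beta_j>1-\delta$.* Suppose $z_l\ne\tau(z_j)$ for some $l>j$. Since $\varphi_j'\ge1$, moving $z_l$ towards $\tau(z_j)$ decreases $h$ at rate at least
$$\tfrac12(1-\delta-P\delta)-nP\delta\ge\tfrac14>\delta.$$
This contradicts the KKT condition, so $D_j=0$.

In both cases $h_j\le\varphi_j(D_j)\le PD_j\le nP^2\sqrt\delta$. Now (6) gives the claim. ∎

**A vector field.** For $x=(z,z')\in Z^2$ put
$$H(x)=h(z)+h(z'),\qquad p(x)=(z_1,z_1').$$
Give a pair of words $(a,a')$ the colour
$$\chi\big(\iota(a)-q^{n-1}+1,\ \iota(a')-q^{n-1}+1\big).$$
Represent the colours $1,2,0$ by the vectors $(1,0),(0,1),(-1,-1)$ respectively.

Round the coordinates of $x$ independently: a coordinate $r\in[b,b+1]$, with $b\in\mathbb Z$, becomes $b+1$ with probability $S(3(r-b)-1)$ and becomes $b$ otherwise. Only undecided coordinates are rounded randomly. Let $\tilde F(x)$ be the expected colour vector, and put
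$$F(x)=S(2-12H(x))\,\tilde F(x).$$

Since $\tilde F$ is multilinear in the rounding probabilities, $F$ is tame. Also $\|F\|\le\sqrt2$.

If $H\ge1/6$, then $F$ and its derivative vanish. If $H<1/6$, Lemma 7(b) shows that the rounding has at most four outcomes, which correspond to corners of one unit square. So four queries to $\chi$ determine $F$ and its derivative.

Call $x$ **revealing** if $H(x)<1/6$ and these outcomes carry all three colours. A revealing point gives a solution of $\chi$. We need two properties of $F$.

* **(F1)** If $x$ is not revealing and $H(x)\le1/12$, then $\|F(x)\|\ge1/\sqrt5$.
* **(F2)** $F_i(x)\ge0$ if $p_i(x)\le1/3$, and $F_i(x)\le0$ if $p_i(x)\ge q-1-1/3$.

For (F1), $F(x)$ lies on a segment joining two colour vectors, and each such segment has distance at least $1/\sqrt5$ from the origin. For (F2), a first digit $0$ makes the corresponding argument of $\chi$ at most $0$. A first digit $q-1$ makes it at least $(q-2)q^{n-1}+1\ge m$. The signs then follow from (4).

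## 5. The motor

Let $Y=[0,q-1]^2$.

**Lemma 8.** There are a tame function $g(t;x,y)$ on $\mathbb R\times Z^2\times Y$, periodic in $t$, and a number $\delta_0\in[1/\mathrm{poly},1]$, with the following property. If $(x,y)$ is $\delta_0$-KKT for $g(t;\cdot,\cdot)$ and $x$ is not revealing, then
$$\partial_tg(t;x,y)\ge1 .$$

*Proof.* Write $w=y-p(x)$. By Lemma 7 and tameness, there is a poly bound $K\ge2$ such that:

* every $\delta$-KKT point of $H$ satisfies $H\le K\sqrt\delta$;
* all partial derivatives of $H$, and of $F\cdot w+\frac M2\|w\|^2$ for $|M|\le1$, are at most $K$ in absolute value.

Put $\kappa=288K^3$ and $\mu=6(\kappa K+1)$. Define $G_0=G_4=0$ and

$$\begin{aligned}G_1&=\kappa H+F\cdot w-\tfrac12\|w\|^2,\\ G_2&=\kappa H+F\cdot w+\tfrac12\|w\|^2,\\ G_3&=\kappa H+\tfrac\mu2\|w\|^2 .\end{aligned}$$

For $j=0,1,2,3$ and $t\in[j,j+1]$, let
$$g_0(t;\cdot)=G_j+S(t-j)(G_{j+1}-G_j).$$

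Suppose $0<\delta\le1/20$, the point $(x,y)$ is $\delta$-KKT for $g_0(t;\cdot)$, and $x$ is not revealing. We claim that, for some poly bound $K'\ge1$,

$$\partial_tg_0\ge\tfrac19S'(t-1)-K'\sqrt\delta.\tag{8}$$

Note that $S'(t-1)=0$ outside $[1,2]$.

At a $\delta$-KKT point of any $G$, we can write $\nabla_yG=\nu+r$ with $\|r\|_\infty\le\delta$, where $\nu_i>0$ only if $y_i=q-1$, and $\nu_i<0$ only if $y_i=0$. From $p(x)\in Y$ and (F2) we get

$$\nu\cdot w\ge0,\qquad\text{and}\qquad \nu\cdot F\le0\ \text{ whenever }\|w\|\le1/3.\tag{9}$$

**The interval $[1,2]$.** Here $g_0=\kappa H+F\cdot w+\frac M2\|w\|^2$ with $|M|\le1$. So $x$ is $(2K/\kappa)$-KKT for $H$, which gives $H\le K\sqrt{2K/\kappa}=1/12$. By (F1), $\|F\|\ge1/\sqrt5$.

Suppose $\|w\|\le1/3$. Take the inner product of $F+Mw=\nu+r$ with $F$ and use (9). This gives
$$\|F\|\le\tfrac13+\sqrt2\,\delta<1/\sqrt5,$$
a contradiction. Therefore $\partial_tg_0=S'(t-1)\|w\|^2\ge S'(t-1)/9$.

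**The interval $[2,3]$.** Here $g_0=\kappa H+sF\cdot w+\frac M2\|w\|^2$ with $s\ge0$ and $M\ge1$. Also
$$G_3-G_2=\tfrac{\mu-1}2\|w\|^2-F\cdot w .$$
If $\|w\|>1/3$, this difference is nonnegative, because $(\mu-1)/6\ge\sqrt2$. If $\|w\|\le1/3$, then $sF+Mw=\nu+r$ and (9) give $M\,F\cdot w\le F\cdot r\le2\delta$. In both cases $G_3-G_2\ge-2\delta$, so $\partial_tg_0\ge-3\delta$.

**The intervals $[0,1]$ and $[3,4]$.** On the first, $g_0=\lambda G_1$ with $\lambda=S(t)$ increasing. On the second, $g_0=\lambda G_3$ with $\lambda=S(4-t)$ decreasing. By (2), $|\lambda'|\le6\sqrt\lambda$, so (8) holds if $\lambda=0$.

For $\lambda>0$ put $\delta'=\delta/\lambda$. Then $|\lambda'|\sqrt{\delta'}\le6\sqrt\delta$. It therefore suffices to prove

$$G_1\ge-\mathrm{poly}\sqrt{\delta'}\qquad\text{and}\qquad G_3\le\mathrm{poly}\sqrt{\delta'}$$

at $\delta'$-KKT points of $G_1$ and $G_3$ respectively. For $\delta'>1$ both follow from tameness. So let $\delta'\le1$.

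For $G_1$ we have $F-w=\nu+r$ with $\|r\|_\infty\le\delta'$. By (9),
$$G_1\ge(F-w)\cdot w\ge r\cdot w\ge-2q\delta' .$$

For $G_3$ we first show that $\mu|w_i|\le\delta'$ for $i=1,2$. Suppose $\mu w_i>\delta'$, the other sign being symmetric. The KKT condition for $y_i$ forces $y_i=q-1$. Since $p_i<y_i$, the KKT condition for the coordinate $p_i$ of $x$ gives

$$\mu w_i\le\kappa\,\partial_{p_i}H+\delta'.\tag{10}$$

Hence $w_i\le(\kappa K+1)/\mu=1/6$. Lemma 7(a) now gives $\partial_{p_i}H=0$, and (10) contradicts $\mu w_i>\delta'$.

It follows that $x$ is $(2\delta'/\kappa)$-KKT for $H$. Therefore $G_3\le K\sqrt{2\kappa\delta'}+\delta'^2/\mu$. This completes the proof of (8).

**Closing the loop.** On $[0,4]$ put
$$g=72g_0+2t-8S(t-1).$$
At both $t=0$ and $t=4$ we have $g\equiv0$ and $\partial_tg\equiv2$. So $g$ extends to a tame 4-periodic function. By (8), $\partial_tg\ge2-72K'\sqrt\delta$ at its non-revealing $\delta$-KKT points. Take $\delta_0=(72K')^{-2}$. ∎

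## 6. Cancelling critical points

Let $\Lambda=\{0,\dots,q-1\}^{2n}\times\{0,1,2\}$. A *domino* is a unit segment joining two points of $\Lambda$.

**Lemma 9.** There is a family of disjoint dominoes such that every uncovered point of $\Lambda$ gives a solution of $\chi$. The domino covering a given point, if there is one, can be found with $O(1)$ queries to $\chi$.

*Proof.* Consecutive words are lattice neighbours. So it suffices to construct the family in $\{0,\dots,N-1\}^2\times\{0,1,2\}$ and apply $\iota^{-1}$ to the first two coordinates.

Cut each unit square $[i,i+1]\times[j,j+1]$ of $[0,m]^2$ along its antidiagonal. Place its lower triangle at $(2i+j,\,j)$ and its upper triangle at $(2i+j+1,\,j)$. This is an injection into $\{0,\dots,N-1\}^2$. Triangles that share an edge become lattice neighbours.

As in the usual proof of Sperner's lemma, call an edge with colours 1 and 2 a *door*, to be crossed with colour 1 on the left. A triangle that is not trichromatic has either no doors, or one entrance and one exit. A trichromatic triangle has exactly one door. By (4), the only boundary door enters the triangle placed at $o=(0,0)$.

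For a grid point $v$, let $\epsilon(v)\in\{0,1\}$ be the parity of $v_1+v_2$. Put $v^+=(v,\epsilon(v))$ and $v^-=(v,1-\epsilon(v))$. Use the following dominoes.

* Join $v^+$ to $v'^-$ whenever a door leads from $v$ to $v'$. These two points lie in the same layer.
* Join $v^+$ to $v^-$ whenever $v$ has no door or represents no triangle.
* Join $o^-=(o,1)$ to $(o,2)$.
* Tile the rest of layer 2, using horizontal dominoes in the row of $o$ and vertical ones elsewhere. This is possible because $N$ is odd.

These dominoes are disjoint and locally computable. Every uncovered point is $v^+$ or $v^-$ for a trichromatic triangle $v$. ∎

**The objective.** Let $U=[-\frac12,q-\frac12]^{2n}\times[-\frac12,\frac52]$. Define a 2-periodic function $\psi$ by
$$\psi(0)=0,\qquad\psi'(r)=(-1)^{\lfloor r\rfloor}\operatorname{dist}(r,\mathbb Z).$$
The critical points of $\sum_j\psi(u_j)$ in $U$ are exactly the points of $\Lambda$. We use the motor to cancel the two ends of each domino.

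For a domino $I=[b,b+e_i]=\prod_jI_j$, set
$$i(I)=i,\qquad\sigma_I=-(-1)^{b_i},\qquad\alpha_I(u)=\prod_jS\big(2-8\operatorname{dist}(u_j,I_j)\big).$$
The function $\alpha_I$ equals 1 within $\ell_\infty$-distance $1/8$ of $I$, and $|\partial_j\alpha_I|\le12$. Its support is the closed $1/4$-neighbourhood of $I$ in that norm. These supports are pairwise disjoint and do not meet $\partial U$. The sign $\sigma_I$ is chosen so that

$$\sigma_I\psi'(u_i)\ge\tfrac18\qquad\text{if }\ \tfrac18\le\operatorname{dist}(u_i,I_i)\le\tfrac14.\tag{11}$$

Let $R\ge1$ be a poly bound on $|g|$ and $|\partial_tg|$, and put $\omega=384R$. Define

$$f_0(u,x,y)=\sum_j\psi(u_j)+\frac1\omega\sum_I\alpha_I(u)\,g\big(\sigma_I\,\omega\,u_{i(I)};\,x,y\big),$$

where $I$ runs over the family from Lemma 9. The minimizer controls the $4n+1$ coordinates of $(u,x)\in U\times Z^2$. The maximizer controls $y\in Y$.

Near any point at most one domino contributes, so $f_0$ is tame. That domino covers the lattice point nearest to $u$. Hence $O(1)$ queries to $\chi$ determine $f_0$ and $\nabla f_0$.

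**Lemma 10.** Let $(u,x,y)$ be $\delta_1$-KKT for $f_0$, where $\delta_1=\delta_0/(32R\omega)$. Then either $x$ is revealing, or the lattice point nearest to $u$ is an uncovered point of $\Lambda$.

*Proof.* Assume $x$ is not revealing. If $u_j$ is at its lower endpoint, then $\partial_{u_j}f_0=-1/2$. If it is at its upper endpoint, then $\partial_{u_j}f_0=1/2$. Both violate the KKT condition. So $u$ is interior, and $|\partial_{u_j}f_0|\le1/32$ for all $j$.

Suppose $u$ lies in the support of some $\alpha_I$. Write $i=i(I)$, $\sigma=\sigma_I$, $\alpha=\alpha_I(u)$ and $\theta=\partial_tg(\sigma\omega u_i;x,y)$. Then

$$\partial_{u_j}f_0=\psi'(u_j)+\mathbf 1_{j=i}\,\sigma\alpha\theta+\xi_j,\qquad|\xi_j|\le\frac{12R}{\omega}=\frac1{32}.$$

If $\alpha\ge1/(32R)$, then $(x,y)$ is $\delta_0$-KKT for $g(\sigma\omega u_i;\cdot,\cdot)$, and Lemma 8 gives $\theta\ge1$. Otherwise $|\alpha\theta|\le1/32$. In either case $\alpha\theta\ge-1/32$.

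For $j\ne i$ we get $|\psi'(u_j)|\le1/16$, so $\operatorname{dist}(u_j,I_j)\le1/16$. Now consider the coordinate $i$.

* If $\operatorname{dist}(u_i,I_i)\le1/8$, then $\alpha=1$, and $\sigma\,\partial_{u_i}f_0\ge-\frac12+1-\frac1{32}$.
* Otherwise (11) gives $\sigma\,\partial_{u_i}f_0\ge\frac18-\frac1{32}-\frac1{32}$.

Both bounds exceed $1/32$, a contradiction.

Thus $u$ lies in no support. Then $\operatorname{dist}(u_j,\mathbb Z)=|\partial_{u_j}f_0|\le1/32$ for every $j$, so $u$ is within $\ell_\infty$-distance $1/32$ of a point of $\Lambda$. That point is uncovered, since otherwise $u$ would lie in a support. ∎

**Proof of Proposition 6.** Rescale each coordinate of the domain to $[0,1]$, and divide $f_0$ by a large enough poly bound $A$. The resulting function $f$ satisfies the normalization of Section 1. Every $(\delta_1/A)$-KKT point of $f$ corresponds to a $\delta_1$-KKT point of $f_0$.

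Take an $\varepsilon$-stationary point of $f$, with $\varepsilon<1/4$. Move each coordinate that is within $\sqrt\varepsilon$ of an endpoint to that endpoint. Any coordinate direction that is still feasible had more than $\sqrt\varepsilon$ of room before the move. By (1), its rate of improvement was at most $\sqrt\varepsilon$. The move changes the gradient by at most $\sqrt{(d+2)\varepsilon}$.

The new point is therefore $(1+\sqrt{d+2})\sqrt\varepsilon$-KKT. For $\varepsilon=(nq)^{-C_1}$ with $C_1$ a large enough integer, Lemmas 9 and 10 give a solution of $\chi$.

Finally, $\iota$ and $\iota^{-1}$ are computed digit by digit. All the functions used are explicit piecewise polynomials of degree $O(n)$, built from rational constants with $O(\log nq)$ bits. This gives the time bound. ∎

## 7. Proofs of Theorems 2 and 3

**Theorem 2, upper bound.** An exact stationary point exists, and the left sides of (1) are 2-Lipschitz in $(x,y)$. So a grid of mesh at most $\varepsilon/\sqrt{d+k}$ contains an $\varepsilon$-stationary point. For $k\le d$ and $\varepsilon\le1/d$, such a grid needs only $(1/\varepsilon)^{O(d)}$ points.

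**Theorem 2, lower bound.** Put $n=\lfloor(d-1)/4\rfloor$, so that $n\ge d/8$. Let $q$ be the largest odd integer with $q^{2C_1}\le1/\varepsilon$. If $C\ge2C_1$, then
$$q\ge n,\qquad q\ge(1/\varepsilon)^{1/(4C_1)},\qquad\varepsilon\le(nq)^{-C_1}.$$
Apply Proposition 6, and add unused variables to reach the dimensions $(d,k)$. By Fact 5(b),
$$Q(d,k,\varepsilon)=\Omega(q^n)=\Omega\big((1/\varepsilon)^{d/(32C_1)}\big).$$
Increasing $C$ absorbs the constant factor into the exponent. ∎

**Theorem 3.** Take a circuit instance of Brouwer$(m_0)$. For case 1, let $q=3$ and let $n$ be least with $3^n\ge3m_0$. Then $d=4n+1$ and $\varepsilon=(3n)^{-C_1}$. For case 2, let $n=1$ and let $q$ be the least odd integer with $q\ge3m_0$. Then $d=5$, and $\varepsilon=q^{-C_1}$ has $O(\log m_0)$ bits. In both cases Proposition 6 is a polynomial-time reduction, and Fact 5(a) applies. ∎

**What remains open.** I do not know whether the exponent 4 in Theorem 1 is optimal. Theorem 2 does not determine the complexity for $\varepsilon>d^{-C}$. Theorem 3 leaves open the exact complexity class in the smallest dimensions, including $d=k=1$.
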